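\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Variational Estimates along Green Lines:\\ Fatou's Theorem Holds in the Plane and Fails in Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D\subset\R^d$ be a bounded domain and $u$ a nonnegative harmonic function on $D$. When $\partial D$ has no regularity, the gradient lines of the Green function take the place of radii. For $d=2$ we prove that $u$ has finite $r$-variation for every $r>2$, and hence a limit, along almost every Green line. The estimates hold in every domain, with constants independent of the domain. For every $d\geq3$ we construct a bounded domain and a bounded harmonic function that diverges along almost every Green line.
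\end{abstract}

\section{Introduction}

By Fatou's theorem, a nonnegative harmonic function $u$ on the unit disc has a limit along almost every radius. Its radial variation $\int_0^1|\nabla u(r\theta)|\dd r$ can be infinite for almost every $\theta$ \cite{Rudin}, but Bourgain \cite{B1,B2} proved that it is always finite for some $\theta$. Havin and Mozolyako \cite{HM} carried this over to $C^2$ domains in $\R^d$, and Lipschitz domains were treated in \cite{MR2,FMR}. M\"uller and Riegler \cite{MR1} bounded Jones' variational integral on the ball and asked what survives on multiply connected and on rough domains. Recently Fromherz \cite{F} bounded that integral on $C^{1,\mathrm{Dini}}$ domains, and a conical variation on Lipschitz domains.

The segments and cones used in these results exist because the boundary is regular. An arbitrary domain still has a canonical family of radii. Fix $o\in D$ and let $G$ be the Green function with pole $o$. The \emph{Green lines} are the trajectories of $-\nabla G$ that issue from $o$, and the \emph{Green measure} $m$ is the uniform distribution of their initial directions. In a simply connected plane domain they are the images of the radii under the Riemann map.

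The theory of Green lines is due to Brelot and Choquet \cite{BC}. Functions with finite Dirichlet integral have limits along almost every Green line (Godefroid \cite{Go}), and almost every Green line converges in the Kuramochi compactification (Maeda \cite{Ma}; see also \cite{Ik}). For bounded harmonic functions, Parreau \cite{Pa} proved Fatou's theorem along Green lines on regular Riemann surfaces for which the critical values of $G$ are summable; see also Hasumi \cite{Ha}. To our knowledge it has remained undecided whether Fatou's theorem holds along the Green lines of a general domain, in the plane as well as in space.

This paper decides the question in every dimension. For a continuous real function $\varphi$ on an interval and $I=[a,b]$, let $N_I(\varphi)$ be the number of crossings of $I$. This is the supremum of all $k$ for which there are $t_0<\dots<t_k$ at which $\varphi$ is alternately $\leq a$ and $\geq b$, in either order. Let
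\[
V_r(\varphi):=\sup_{t_0<\dots<t_k}\Big(\sum_j|\varphi(t_j)-\varphi(t_{j-1})|^r\Big)^{1/r}.
\]

\begin{theorem}\label{thm:plane}
Let $D\subset\R^2$ be a bounded domain and let $u\geq0$ be harmonic on $D$. For every compact interval $I\subset[0,\infty)$, every $r>2$ and every $\lambda>0$,
\begin{equation}\label{eq:main}
\int N_I(u\circ\gamma)\dd m(\gamma)\leq C\,\frac{u(o)}{|I|},\qquad
m\{\gamma:V_r(u\circ\gamma)>\lambda\}\leq C_r\,\frac{u(o)}{\lambda}.
\end{equation}
Here $C$ is absolute and $C_r$ depends only on $r$. In particular, $u$ has a finite limit along almost every Green line.
\end{theorem}

\begin{theorem}\label{thm:space}
For every $d\geq3$ there are a bounded domain $D\subset\R^d$, a point $o\in D$ and a bounded positive harmonic function $u$ on $D$ such that, for $m$-almost every Green line $\gamma$ issuing from $o$, the function $u$ has no limit along $\gamma$.
\end{theorem}

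The inequalities \eqref{eq:main} are those of Doob and L\'epingle \cite{Le,PX}, with Green lines in place of Brownian paths. We derive them from a comparison that does not involve harmonicity. Let $X$ be Brownian motion started at $o$ and stopped at its exit time $\tau$ from $D$.

\begin{theorem}\label{thm:comp}
Let $D\subset\R^2$ be a bounded domain and $u:D\to\R$ continuous. Divide a compact interval $I$ into eight equal intervals $I_1,\dots,I_8$. Then, with an absolute constant $C$,
\[
\int N_I(u\circ\gamma)\dd m(\gamma)\leq C\sum_{j=1}^8\mathbb E\,N_{I_j}(u\circ X).
\]
\end{theorem}

The proof of Theorem \ref{thm:comp} fills in the holes of the level sets of $u$. This produces nested simply connected domains, in each of which we build a contour in the manner of Carleson \cite{Ca}. Theorem \ref{thm:space} shows that no such comparison holds for $d\geq3$. Its proof constructs domains in which Green lines pass from one part of the boundary to another while Brownian paths hardly ever do. The mechanism resembles a regenerative heat exchanger.

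All three theorems concern almost every line. We make no claim about exceptional Green lines on which $V_1$ is finite, which would be the analogue of Bourgain points.

\textbf{Plan of the paper:} Section \ref{sec:prel} collects basic facts. Section \ref{sec:main} proves the main lemma for plane domains, and Section \ref{sec:plane} deduces Theorems \ref{thm:comp} and \ref{thm:plane}. Section \ref{sec:space} proves Theorem \ref{thm:space} from a grafting lemma, whose proof occupies Section \ref{sec:graft}. The last two sections are independent of Sections \ref{sec:main} and \ref{sec:plane}.

\section{Preliminaries}\label{sec:prel}

We normalize $-\Delta G=\delta_o$ and let Brownian motion have generator $\Delta$. We write $G_V\sigma$ for the Green potential of a measure $\sigma$ in $V$, and $\mathrm dS$ for surface measure.

If $g$ is harmonic, the flow of $-\nabla g$ preserves volume. Hence the \emph{flux} of a family of trajectories, that is, the integral of $|\partial_ng|$ over a cross section, does not depend on the section. The Green measure is the flux of $G$, and may be computed on any small sphere around $o$. In flow coordinates the volume element is flux times time. Therefore
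\begin{equation}\label{eq:flux}
\int\Big(\int_\gamma\rho\dd s\Big)\dd m(\gamma)\leq\int_D\rho\,|\nabla G|\dd x\qquad\text{for all Borel }\rho\geq0.
\end{equation}

We refer to continuous dependence for ordinary differential equations as \emph{stability}. If $\tilde g-g$ is small in $C^2$ near a compact arc of a trajectory of $-\nabla g$, then the trajectories of $-\nabla\tilde g$ through nearby points stay close to that arc. If the arc ends transversally on a smooth boundary, they end at nearby points.

For a nonnegative, locally Lipschitz subharmonic function $g$ and a compactly supported Lipschitz function $\psi$, Caccioppoli's inequality states that $\int\psi^2|\nabla g|^2\leq4\int g^2|\nabla\psi|^2$. With the Cauchy--Schwarz inequality it gives
\begin{equation}\label{eq:cacc}
\int|\nabla(\psi^2)|\,|\nabla g|\leq4\Big(\sup_{\operatorname{supp}\psi}g\Big)\int|\nabla\psi|^2 .
\end{equation}

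Let $\mathbb H$ be the upper half plane. For a dyadic interval $J\subset\R$ put $W_J:=J\times[|J|,2|J|]$, and let $z_J$ be the center of this square. Put $B_J:=B(z_J,|J|)$ and $B_J^*:=B(z_J,\frac54|J|)$, and let $\alpha_J$ be normalized area measure on $B_J^*$. The explicit formula for $G_{\mathbb H}$ gives
\begin{equation}\label{eq:green}
G_{\mathbb H}\alpha_J(z)\sim\frac{|J|\operatorname{Im}z}{|z-\bar z_J|^2}\lesssim G_{\mathbb H}(z,y)\qquad(z\in\mathbb H,\ y\in B_J).
\end{equation}
Here and in Sections \ref{sec:main} and \ref{sec:plane}, implicit constants are absolute unless indicated.

A family $\mathcal F$ of dyadic intervals \emph{packs} if $\sum_{J\in\mathcal F,\,J\subset Q}|J|\lesssim|Q|$ for all dyadic $Q$. By \eqref{eq:green} and the invariant characterization of Carleson measures \cite[Chapter VI, Lemma 3.3]{Ga},
\begin{equation}\label{eq:carleson}
\sum_{J\in\mathcal F}G_{\mathbb H}\alpha_J\lesssim1\qquad\text{if $\mathcal F$ packs.}
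\end{equation}

\section{The Main Lemma}\label{sec:main}

\begin{lemma}[Main Lemma]\label{lem:main}
Let $D\subset\R^2$ be a bounded domain with smooth boundary. Let $K\subset\Ch$ be a continuum with $o$ in its interior, and let $E\subset\Ch\setminus K$ be the closure of an open set with smooth boundary. Write $n(\cdot)$ for the number of passages of a path from $K$ to $E$. Then
\[
\int n(\gamma)\dd m(\gamma)\lesssim\mathbb E\,n(X)+\mathbb P(X_\tau\notin K).
\]
\end{lemma}

The components of $\Ch\setminus K$ are simply connected, although their intersections with $D$ need not be. The next lemma provides a cut-off function in each component, without reference to $D$. Its stopping time argument follows Carleson's contour construction, and Step 1 is a form of Hall's lemma; see \cite[Chapter VIII]{Ga}.

\begin{lemma}\label{lem:cut}
Let $V\subset\Ch$ be conformally equivalent to $\mathbb H$, and let $E\subset V$ be the compact closure of an open set with smooth boundary. Let $s(z)$ be the probability that Brownian motion from $z$ hits $E$ before leaving $V$. There are a Lipschitz function $\phi\geq0$ and a measure $\sigma$ with bounded density, both compactly supported in $V$, such that $\phi\geq1$ on $E$, $G_V\sigma\lesssim s$, and
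\[
\int_V|\nabla\phi|\,|\nabla g|\dd x\lesssim\int_Vg\dd\sigma
\]
for every nonnegative, locally Lipschitz subharmonic function $g$ on $V$.
\end{lemma}

\begin{proof}
By conformal invariance we may take $V=\mathbb H$. The function $s$ is locally Lipschitz, and $s=G_{\mathbb H}\mu$ for a measure $\mu$ on $E$. Put $s_J:=\min_{W_J}s$. Comparison with the harmonic measure of $W_J$ gives $s\gtrsim s_J$ on $B_J^*$.

Let $h_J$ be the harmonic function on $B_J$ with boundary values $s$, so that $0\leq h_J\leq s$. By Harnack's inequality there is an absolute constant $b>0$ such that
\begin{equation}\label{eq:h}
h_J\leq\tfrac12\text{ on }W_J\qquad\text{whenever }s_J<b.
\end{equation}
Call $J$ \emph{high} if $s_J\geq b$ and \emph{low} if $s_J\leq a$, where $a<b$ is chosen in Step 1. All but finitely many intervals are low.

\textbf{Step 1: High intervals inside a low one.} Let $J_1,J_2,\dots$ be disjoint high subintervals of a low interval $L$, and put $p:=\sum_kG_{\mathbb H}\alpha_{J_k}$. We have $p\lesssim1$ by \eqref{eq:carleson}, and $s\gtrsim b$ on each $B_{J_k}^*$. The maximum principle gives $s\gtrsim bp$ on $\mathbb H$. On $W_L$ we have $p\gtrsim\sum|J_k|/|L|$ by \eqref{eq:green}. Hence $\sum|J_k|\lesssim(a/b)|L|$. We fix an absolute $a$ for which
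\begin{equation}\label{eq:half}
\sum_k|J_k|\leq\tfrac12|L|.
\end{equation}

\textbf{Step 2: The contour.} Let $\mathcal R$ be the family of all $J$ that are contained in a high interval $J'$ with no low interval $L$ satisfying $J\subset L\subset J'$. It contains all high intervals and no low ones, so it is finite.

Call $T$ a \emph{switch} if exactly one of $T$ and its parent belongs to $\mathcal R$. Along any decreasing chain of intervals the switches are alternately high and low. By \eqref{eq:half}, the switches pack.

Let $\partial\mathcal R$ consist of those $J\in\mathcal R$ for which $W_J$ touches some $W_{J'}$ with $J'\notin\mathcal R$. For such a pair, some switch $T$ contains exactly one of $J$ and $J'$, and that one shares an endpoint with $T$. Each $T$ has at most two subintervals of each length that share an endpoint with it. So these subintervals pack, and so do their neighbors. Thus $\partial\mathcal R$ packs.

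Put $\chi_J:=(1-8\operatorname{dist}(\cdot,W_J)/|J|)_+$ and $\phi_0:=\max_{J\in\mathcal R}\chi_J^2$. Then $\phi_0=1$ on $\bigcup_{J\in\mathcal R}W_J$, and $|\nabla\phi_0|\leq\sum_{J\in\partial\mathcal R}|\nabla(\chi_J^2)|$ almost everywhere. By \eqref{eq:cacc} and the sub-mean value property,
\[
\int|\nabla\phi_0||\nabla g|\lesssim\sum_{J\in\partial\mathcal R}\sup_{B_J}g\lesssim\int g\dd\sigma_0,\qquad\sigma_0:=\sum_{J\in\partial\mathcal R}\alpha_J.
\]
We have $G_{\mathbb H}\sigma_0\lesssim1$ by \eqref{eq:carleson}, and $s\gtrsim a$ on the support of $\sigma_0$. Hence $G_{\mathbb H}\sigma_0\lesssim s$ by the maximum principle.

\textbf{Step 3: The rest of $E$.} Let $\mathcal S$ be the finite family of all $J\notin\mathcal R$ for which $W_J$ meets $E$. For $J\in\mathcal S$ define, on $B_J$,
\[
\psi_J:=\min\big(1,(4(s-h_J)-1)_+\big).
\]
This function has compact support in $B_J$, and it equals $1$ on $E\cap W_J$ by \eqref{eq:h}. Moreover
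\[
\int|\nabla\psi_J|^2=4\int\nabla\psi_J\cdot\nabla(s-h_J)=4\int\psi_J\dd\mu\leq4\mu(B_J).
\]
With $\sigma_1:=\sum_{J\in\mathcal S}\mu(B_J)\alpha_J$, inequality \eqref{eq:cacc} gives $\sum_J\int|\nabla(\psi_J^2)||\nabla g|\lesssim\int g\dd\sigma_1$. By \eqref{eq:green} and the bounded overlap of the discs $B_J$, we have $G_{\mathbb H}\sigma_1\lesssim G_{\mathbb H}\mu=s$.

Now take $\phi:=\phi_0+\sum_{J\in\mathcal S}\psi_J^2$ and $\sigma:=\sigma_0+\sigma_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Apply Lemma \ref{lem:cut} in each of the finitely many components of $\Ch\setminus K$ that meet $E$, and add the resulting functions and measures. Extended by zero, $G$ is subharmonic and locally Lipschitz on $\Ch\setminus\{o\}$. Every passage from $K$ to $E$ contributes at least $1$ to $\int_\gamma|\nabla\phi|\dd s$. So \eqref{eq:flux} gives
\begin{equation}\label{eq:reduce}
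\int n(\gamma)\dd m\leq\int|\nabla\phi||\nabla G|\lesssim\int G\dd\sigma .
\end{equation}

The right side is the expected integral of the density of $\sigma$ along $X$. Let $X$ continue beyond $\tau$, and put $T_0':=0$. Let $T_j$ be the first time after $T_{j-1}'$ at which $X$ hits $\operatorname{supp}\sigma$, and $T_j'$ the first time after $T_j$ at which it hits $K$. By the strong Markov property and $G_V\sigma\lesssim s$,
\[
\int G\dd\sigma\lesssim\sum_j\mathbb E\big[s(X_{T_j});\,T_j<\tau\big]=\sum_j\mathbb P\big(T_j<\tau,\ X\text{ hits $E$ during }[T_j,T_j']\big).
\]
Suppose the last event occurs for some $j$. If $E$ is hit before time $\tau$, then $[T_{j-1}',T_j']\cap[0,\tau)$ contains a passage from $K$ to $E$. Otherwise $T_j<\tau<T_j'$, which happens for at most one $j$ and forces $X_\tau\notin K$. Hence the sum is at most $\mathbb E\,n(X)+\mathbb P(X_\tau\notin K)$.
\end{proof}

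\section{Proof of Theorems \ref{thm:comp} and \ref{thm:plane}}\label{sec:plane}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
After an affine change of $u$ we may assume that $I=[0,8]$ and $u(o)\leq4$.

\textbf{Step 1: Reduction.} It suffices to prove
\begin{equation}\label{eq:goal}
\int N_{[1,7]}(u\circ\gamma)\dd m\lesssim\mathbb E\big[(N_{[3,4]}+N_{[4,5]}+N_{[5,6]})(u\circ X)\big]
\end{equation}
when $D$ is smooth and $u$ is continuous on $\overline D$. Indeed, exhaust a general $D$ by smooth domains $D_l$ with Green functions $G_l$. The harmonic functions $G-G_l$ tend to zero locally uniformly, so the Green measures, computed on a fixed small sphere, converge. Let $\gamma$ and $\gamma_l$ be the Green lines of $D$ and $D_l$ through the same point of this sphere. By stability, $N_{[0,8]}(u\circ\gamma)\leq\liminf_lN_{[1,7]}(u\circ\gamma_l)$; inside the sphere we use that $u<5$ there, and the lines are followed from their common point. Fatou's lemma now applies, and the right side of \eqref{eq:goal} increases with the domain.

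\textbf{Step 2: Nested continua.} Extend $u$ continuously to $\Ch$. Put $F_k:=\{u\leq5\}$ for even $k$ and $F_k:=\{u\geq4\}$ for odd $k$. Let $K_0$ be the component of $F_0$ that contains $o$. For $k\geq1$ let $K_k$ be the component of $K_{k-1}\cup F_k$ that contains $K_{k-1}$. By induction,
\[
u=5\text{ on }\partial K_k\quad(k\text{ even}),\qquad u=4\text{ on }\partial K_k\quad(k\text{ odd}).
\]
By uniform continuity, $K_k$ contains a neighborhood of $K_{k-1}$ of fixed width. So $K_k=\Ch$ for large $k$.

The \emph{depth} of a point is the least $k$ such that the point lies in $K_k$. The set $Z_k$ of points of depth $k$ is contained in $F_k$. So points with $u\geq7$ have odd depth and points with $u\leq1$ have even depth. For $k\geq1$ choose a smoothly bounded compact set $E_k$, possibly empty, with
\begin{align*}
Z_k\cap\{u\geq7\}&\subset E_k\subset Z_k\cap\{u>6\}&&(k\text{ odd}),\\
Z_k\cap\{u\leq1\}&\subset E_k\subset Z_k\cap\{u<3\}&&(k\text{ even}).
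\end{align*}
This is possible because the sets on the left are compact and those on the right are open. Let $n_k$ count the passages from $K_{k-1}$ to $E_k$.

\textbf{Step 3: Counting.} The endpoints of an arc on which $u$ crosses $[1,7]$ have different depths. If the larger depth is $k$, the arc joins $K_{k-1}$ and $E_k$. Since Green lines start in $K_0$, we get $N_{[1,7]}(u\circ\gamma)\leq2\sum_kn_k(\gamma)$. Lemma \ref{lem:main} yields
\[
\int N_{[1,7]}(u\circ\gamma)\dd m\lesssim\mathbb E\sum_{k\geq1}n_k(X)+\mathbb E\,\operatorname{depth}(X_\tau).
\]

If $X_\tau$ has depth $k$, then $X$ meets $\partial K_0,\dots,\partial K_{k-1}$ in this order. Hence $k\leq N_{[4,5]}(u\circ X)$.

For odd $k$, a passage from $K_{k-1}$ to $E_k$ crosses $\partial K_{k-1}$, where $u=5$. It therefore ends within an excursion of $u\circ X$ above $5$ that begins during the passage and exceeds $6$. The depth is constant during such an excursion. So different passages, for equal or different $k$, end in different excursions, and $\sum_{k\text{ odd}}n_k(X)\leq N_{[5,6]}(u\circ X)$. In the same way $\sum_{k\text{ even}}n_k(X)\leq N_{[3,4]}(u\circ X)$. This proves \eqref{eq:goal}.
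\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
The process $u\circ X$ is a nonnegative local martingale. Doob's inequalities for up- and downcrossings give $\mathbb E\,N_J(u\circ X)\leq2u(o)/|J|$ for every interval $J\subset[0,\infty)$. With Theorem \ref{thm:comp} this is the first inequality in \eqref{eq:main}.

The second follows by the usual counting of jumps, as in \cite{PX}. We may assume $\lambda\geq2u(o)$. A line on which $\sup u>\lambda$ crosses $[\lambda/2,\lambda]$, so such lines have measure $\lesssim u(o)/\lambda$. Let $\mathcal D_k$ be the partition of $[0,\lambda]$ into $2^k$ equal intervals. An increment of size between $2\lambda2^{-k}$ and $4\lambda2^{-k}$ crosses an interval of $\mathcal D_k$. On the remaining lines we therefore have
\[
V_r(u\circ\gamma)^r\leq\sum_{k\geq0}(4\lambda2^{-k})^r\sum_{J\in\mathcal D_k}N_J(u\circ\gamma).
\]
The integral of the right side is at most $C4^r\lambda^{r-1}u(o)\sum_k2^{k(2-r)}$, and Chebyshev's inequality finishes the proof.
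\end{proof}

\section{Proof of Theorem \ref{thm:space}}\label{sec:space}

From now on $d\geq3$. The domain will be an increasing union of smooth domains, each obtained from the previous one by attaching many small chambers through thin tubes.

\subsection{Systems and grafting}

\begin{definition}
A \emph{system} is a pair $(\Omega,g)$, where $\Omega\subset\R^d$ is a bounded open set with $C^\infty$ boundary and connected exterior, and $g$ is of one of two kinds.
\begin{enumerate}
\item $\Omega$ is connected and $g=G_\Omega(o,\cdot)$.
\item $g=\sum_iw_iP_\Omega(\cdot,\zeta_i)$ is a finite sum of Poisson kernels with weights $w_i>0$. The points $\zeta_i\in\partial\Omega$ are called \emph{inlets}. The boundary is flat near each inlet, and every component of $\Omega$ has at least one.
\end{enumerate}
The point $o$, or the inlets, are the \emph{sources}, and the trajectories of $-\nabla g$ are the \emph{lines}. The \emph{flux} on the boundary is $\mathrm d\omega:=\partial_ng\dd S$, where $n$ is the inward normal.
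\end{definition}

The density of $\omega$ is positive by Hopf's lemma, and $\omega$ is finite away from the inlets. A copy of a system scaled by $\delta$ carries the function $\delta^{2-d}g(\cdot/\delta)$, so that fluxes are unchanged.

Near an inlet, placed at the origin, reflection gives $g=cx_d|x|^{-d}+h$ with $h$ harmonic and odd in $x_d$. Hence $x\cdot\nabla g<0$ in a small half ball, and every line that meets this half ball starts at the inlet. This persists when $h$ is changed slightly in $C^2$. We call the half ball a \emph{trap} and its spherical part a \emph{gate}. For the source $o$ we use a small ball and its boundary sphere.

Since the flow preserves volume, almost no line spends infinite time outside the traps. So, up to null sets, the lines define a flux preserving bijection from the gates onto the part of $\partial\Omega$ outside the traps.

Call a subset of $\partial\Omega$ \emph{regular} if it is relatively open and its relative boundary has measure zero. By stability, the endpoints of the lines from a given inlet form a regular set. A \emph{step function} takes finitely many values, on regular sets that cover $\partial\Omega$ up to a null set. We ignore null sets, and write $u$, $u'$, $\tilde u$ for the Poisson integrals of step functions $f$, $f'$, $\tilde f$.

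Let $\omega_i$ be the flux of $w_iP_\Omega(\cdot,\zeta_i)$, so that $\omega=\sum\omega_i$. If $f$ is constant near $\zeta_i$, the symmetry of the Green function gives
\begin{equation}\label{eq:heat}
w_i\,\partial_nu(\zeta_i)=\int\big(f-f(\zeta_i)\big)\dd\omega_i .
\end{equation}

The following lemma feeds nearly all lines that end in a set $A$ into copies of a second system.

\begin{lemma}[Grafting]\label{lem:graft}
Let $(\Omega,g)$ and $(\Omega',g')$ be systems with step functions $f$ and $f'$. Suppose that the sources of $\Omega'$ are inlets, divided into \emph{feed inlets} and \emph{side inlets}. Let $A\subset\partial\Omega$ and $W\subset\partial\Omega'$ be regular sets, and let $Y$ be the set of endpoints outside $W$ of lines from feed inlets. Assume the following.
\begin{itemize}
\item $\overline A$ contains no inlet, $\overline W$ contains no side inlet, and $W$ contains the feed inlets.
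\item Almost every line that ends in $W$ starts at a feed inlet, and $\omega'(Y)=\omega(A)>0$.
\item For some constant $\theta$ we have $f=\theta$ on $A$ and $f'=\theta$ on $W$, and
\begin{equation}\label{eq:balance}
\sum_{\mathrm{feed}}w_i\,\partial_nu'(\zeta_i)=0.
\end{equation}
\end{itemize}
Then for every $\eps>0$ there is a system $(\tilde\Omega,\tilde g)$ with a step function $\tilde f$ and the following properties. The set $\tilde\Omega$ lies in the $\eps$-neighborhood of $\Omega$. It contains $\Omega$ and finitely many disjoint copies $\Omega_j'$ of $\Omega'$, with weights $t_j>0$ satisfying $|\sum t_j-1|<\eps$. Its sources are those of $\Omega$ and the side inlets of the copies, the latter with weights multiplied by $t_j$. Moreover:
\begin{enumerate}
\item[(a)] $\partial\tilde\Omega$ consists of $\partial\Omega\setminus A$, the copies of $\partial\Omega'\setminus W$, and a remainder of flux less than $\eps$. On these parts $\tilde f$ equals $f$, $f'$ and $\theta$, respectively.
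\item[(b)] $|\tilde u-u|<\eps$ on $\Omega$, and $|\tilde u-u'|<\eps$ on each copy.
\item[(c)] $\tilde g-g$ has $C^2$ norm less than $\eps$ on a prescribed compact subset of $\overline\Omega\setminus A$. In each copy, rescaled to the size of $\Omega'$, the same holds for $\tilde g/t_j-g'$ on a prescribed compact subset of $\overline{\Omega'}\setminus W$.
\item[(d)] Up to flux $\eps$, the lines of $\tilde g$ that end in the copies of $Y$ are those that cross the gates of $\Omega$ at the same points as the lines of $g$ that end in $A$.
\end{enumerate}
\end{lemma}

\subsection{Exchangers}

\begin{definition}
An \emph{exchanger} is a system whose inlets are colored $0$ and $1$, together with a regular set $F\subset\partial\Omega$. We require that $F$ contains the inlets of color $1$ and that $\overline F$ contains no inlet of color $0$. Let $L_c$ be the set of endpoints of the lines from inlets of color $c$, and put
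\[
Y_1:=L_0\cap F,\qquad Y_0:=L_1\setminus\overline F,\qquad W_0:=L_0\setminus\overline F .
\]
We also require $\omega(Y_0)=\omega(Y_1)=1$. Let $\omega^c$ be the sum of the $\omega_i$ of color $c$. The \emph{leak} of the exchanger is
\[
b:=\max\big(\omega^0(F),\ \omega^1(\partial\Omega\setminus F)\big).
\]
\end{definition}

Thus one unit of lines crosses in each direction, whereas at most $b$ units of Brownian paths do. We will show that the leak can be arbitrarily small. The tool is the following construction.

\medskip
\noindent\textbf{Chains.} Fix an exchanger with leak $b<1$, and put
\[
\eta:=\frac{\omega^0(F)}{\omega^0(F)+\omega^0(Y_0)} .
\]
Since $\omega^0(Y_0)=1-\omega^1(Y_0)\geq1-b$, we have $\eta\leq b$. Let $c_0,\dots,c_T\in\{0,1\}$ and $\theta_0,\dots,\theta_T\in[0,1]$ satisfy
\begin{equation}\label{eq:theta}
\theta_{j-1}=(1-\eta)\theta_j+\eta c_j\qquad(1\leq j\leq T).
\end{equation}

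Start with a convex system with one inlet, of \emph{generation} $0$, and a regular set $A_0$ of flux $1$ away from the inlet. Put $f=\theta_0$ on $A_0$ and $f=c_0$ elsewhere.

At stage $j$, graft the exchanger onto $A_{j-1}$. The feed inlets are those of color $0$, the set $W$ is $W_0$, and $g'$ is multiplied by $\omega(A_{j-1})$. Take
\[
f'=\theta_{j-1}\text{ on }W_0,\qquad f'=\theta_j\text{ on }Y_0,\qquad f'=c_j\text{ on }F .
\]
Then $Y=Y_1$, and \eqref{eq:balance} follows from \eqref{eq:heat} and \eqref{eq:theta}. The new inlets form generation $j$. Let $A_j$ be the union of the new copies of $Y_0$, and $Y^j$ the union of the new copies of $Y_1$.

We choose the parameters $\eps$ successively, each one small in terms of the system already built. The final system then has the following properties, up to arbitrarily small errors and sets of arbitrarily small flux.

\begin{enumerate}
\item[(C1)] For $1\leq j\leq T$, the set $Y^j$ has flux $1$, and $f=c_j$ on it. The lines that end in $Y^j$ start at inlets of generation $j-1$ and pass through points where $u=\theta_{j-1}$.
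\item[(C2)] $A_T$ has flux $1$. Outside $A_T\cup\bigcup_jY^j$, we have $f=c_j$ at the endpoints of the lines from generation $j$.
\item[(C3)] The sum of $w_i\partial_nu(\zeta_i)$ over generation $j$ has modulus at most $b|\theta_j-c_j|$ if $j\geq1$, and at most $1$ if $j=0$.
\end{enumerate}

To see this, note that by (c) and stability the lines that end in $A_{j-1}$ before stage $j$ come from generation $j-1$. Near their ends, $u$ is close to $\theta_{j-1}$. So (C1) follows from (b), (c) and (d), and (C2) follows from (a) and (c).

In the exchanger, $f'-c_j$ vanishes on $F$ and is bounded by $|\theta_j-c_j|$. So \eqref{eq:heat} gives the bound in (C3) for $u'$. It passes to $u$ by (b), because a harmonic function that is small and vanishes on a flat disc has small normal derivative at the center. Later stages preserve (C1)--(C3) for the same reasons.

\begin{lemma}\label{lem:leak}
There are exchangers with arbitrarily small leak.
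\end{lemma}

\begin{proof}
\textbf{Step 1: A leak below $1$.} Take a smooth convex domain that is symmetric in a hyperplane, with two symmetric inlets of equal weight, one of each color. No line crosses the hyperplane, so $L_0$ and $L_1$ are the two halves of the boundary. Let $U_0,U_1$ be small symmetric discs around the inlets, and put $F:=U_1\cup(L_0\setminus\overline{U_0})$. By symmetry $Y_0$ and $Y_1$ have the same flux, and the two terms in the definition of the leak are equal. Furthermore
\[
\omega(Y_1)-\omega^0(F)=\omega^1(L_0\setminus U_0)-\omega^0(U_1),
\]
which is positive if the discs are small. After normalizing $g$ we have $b<1$.

\textbf{Step 2: Improvement.} Given an exchanger with leak $b<1$, form the chain with $T$ even, $c_j\equiv j\pmod2$, and $\theta_j\in[0,1]$ determined by $|\theta_j-c_j|=1/(2-\eta)$. These numbers satisfy \eqref{eq:theta}. Give generation $j$ the color $c_j$, and let $F$ be the interior of $\{f=1\}$.

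By (C1) and (C2), the lines of color $0$ that end in $F$ have flux $T/2+O(1)$. The same holds for the lines of color $1$ that end outside $F$. By changing $F$ on a set of flux $O(1)$ away from the inlets, we make these two fluxes equal.

Now $f$ differs from $\mathbf 1_F$ only on a set of flux $O(1)$. By \eqref{eq:heat} and (C3), both $\omega^0(F)$ and $\omega^1(\partial\Omega\setminus F)$ are at most $\frac T2\cdot\frac b{2-\eta}+O(1)$. After normalization we obtain an exchanger with leak at most
\[
\frac{b}{2-b}+O(1/T).
\]
So the infimum $b_*<1$ of all leaks satisfies $b_*\leq b_*/(2-b_*)$. This forces $b_*=0$.
\end{proof}

\begin{lemma}\label{lem:hot}
For every $\beta\in(0,\frac14)$ there are a system $(\Omega',g')$ with only feed inlets, a step function $0\leq f'\leq1$, a set $W$ and a number $\theta\leq\beta$ that satisfy the conditions of Lemma \ref{lem:graft} on $\Omega'$, with the following property. Among the lines that end in $Y$, all but a fraction $\beta$ contain a compact arc in $\Omega'$ on which $u'$ oscillates by more than $\frac12$.
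\end{lemma}

\begin{proof}
Fix $T>2/\beta$. By Lemma \ref{lem:leak} there is an exchanger with $(1-b)^T>\frac34$. Form the chain with $c_j=0$ and $\theta_j=(1-\eta)^{T-j}>\frac34$, and declare all inlets to be feed inlets.

Let $W$ be the interior of $\{f=0\}\setminus\bigcup_jY^j$. Its complement $Y$ consists of the sets $Y^j$, the set $A_T$ and the small remainders. So $\omega(Y)>T$, and $f$ vanishes outside a set of flux less than $2$. Put
\[
\theta:=\frac1{\omega(Y)}\int_Yf\dd\omega\leq\beta,\qquad f':=f+\theta\mathbf 1_W.
\]
Then $\int(f'-\theta)\dd\omega=0$, which is \eqref{eq:balance}.

At the start of every line, $u'$ tends to $\theta<\frac14$. Since $u'\geq u$, property (C1) shows that all lines ending in $Y$, except for flux less than $2$, pass through a point where $u'>\frac34$.
\end{proof}

\subsection{Construction of the domain}

\begin{proof}[Proof of Theorem \ref{thm:space}]
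We construct increasing systems $(\Omega_k,G_k)$ with source $o$ and step functions $f_k$. Let $\Omega_0$ be a ball centered at $o$, and $f_0=0$.

Given $\Omega_{k-1}$, take $\Omega'$, $f'$ and $\theta$ from Lemma \ref{lem:hot} with $\beta=2^{-k-2}$. For each value $c$ of $f_{k-1}$ in turn, graft $\Omega'$ onto the set where $f_{k-1}=c$, after normalizing $g'$. Use the step function
\[
c+\tfrac12(f'-\theta)\quad\text{if }c\leq\tfrac12,\qquad c-\tfrac12(f'-\theta)\quad\text{if }c>\tfrac12,
\]
which still satisfies \eqref{eq:balance}. There are no side inlets, so the result $\Omega_k$ is connected and $G_k$ is its Green function. The range of $f_k$ exceeds the previous one only within $[0,1]$ or by at most $2^{-k-3}$. Hence $-1\leq f_k\leq2$ for all $k$.

By (a), the copies of $Y$ carry nearly all of the harmonic measure of $\Omega_k$. Fix a small sphere $\Sigma$ around $o$. By (b), (c) and stability there is a compact set $S_k\subset\Sigma$, of Green measure at least $1-2^{-k}$ in $\Omega_k$, with this property: every Green line through $S_k$ contains a compact arc in $\Omega_k\setminus\overline{\Omega_{k-1}}$ on which $u_k$ oscillates by more than $\frac15$.

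By compactness and stability, the property persists if $G_k$ and $u_k$ are perturbed by harmonic functions that are small enough on a suitable compact subset of $\Omega_k$. By (b) and (c), we can choose the parameters $\eps$ at all later stages so small that their total effect is such a perturbation, and so that they are summable.

Then $D:=\bigcup_k\Omega_k$ is a bounded domain with Green function $G=\lim G_k$, and $u:=\lim u_k$ is harmonic on $D$ with $-1\leq u\leq2$. We may also assume that $m(S_k)\geq1-2^{1-k}$. By the Borel--Cantelli lemma, almost every Green line of $D$ contains, for all large $k$, an arc in $\Omega_k\setminus\overline{\Omega_{k-1}}$ on which $u$ oscillates by more than $\frac15$. Every compact part of a Green line lies in some $\Omega_k$. So $u+2$ has no limit along such a line.
\end{proof}

\section{Proof of the Grafting Lemma}\label{sec:graft}

We let $\eps$ denote a small parameter of the construction, and show that all errors tend to zero with $\eps$. Constants in $O(\eps)$ depend only on $\Omega'$, $g'$, $W$ and $f'$.

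All tubes below have rounded junctions, so that boundaries stay smooth. Since $d\geq3$, thin tubes can be chosen disjoint and do not disconnect the exterior. When a smooth open set is enlarged, the part of its old boundary that becomes interior is called an \emph{opening}. In the old set, a harmonic function equals the Poisson integral of its values on the openings plus the contribution of the sources in that set.

\medskip
\noindent\textbf{Step 1: A single entrance.} Place a ball above $\Omega'$, separated from it by a horizontal hyperplane, and let $\zeta$ be its top point. Join the feed inlets $\zeta_1,\dots,\zeta_l$ to the lower half of the ball by disjoint arcs in the exterior. Thicken the arcs to tubes of radii $\rho_i\leq\eps$. This gives a set $\Omega^+\supset\Omega'$ that depends smoothly on $(\rho_1,\dots,\rho_l)$, with openings $O_i\subset W\cap B(\zeta_i,2\rho_i)$.

The numbers $p_i:=\int_{O_i}P_{\Omega^+}(\cdot,\zeta)\dd S$ depend continuously on the radii. Comparison with the half space below $\zeta$ shows that $p_i\to0$ as $\rho_i\to0$. By monotonicity in the domain, $p_i$ is bounded below when $\rho_i=\eps$. Both statements are uniform in the other radii.

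The Poincar\'e--Miranda theorem states that a continuous map from a box in $\R^l$ to $\R^l$ has a zero if its $i$-th component has opposite signs on the $i$-th pair of faces. For a small constant $c_0>0$ it provides radii with $p_i=c_0w_i$ for all $i$. We fix this $\Omega^+$.

Let $M\subset\partial\Omega^+$ be an opening of radius about $\rho$ at $\zeta$, which we call the \emph{mouth}. For $h\geq0$ put
\[
q(h):=c_0\int_Mh\dd S,\qquad\hat h:=\int_MP_{\Omega^+}(\cdot,y)h(y)\dd S(y).
\]
The integral $\int_{O_i}P_{\Omega^+}(\cdot,y)\dd S$ is continuous in $y$. So if $\rho$ is small enough, then for all $h$
\begin{equation}\label{eq:prop}
\int_{O_i}\hat h\dd S=(1+O(\eps))\,w_i\,q(h).
\end{equation}
In $\Omega'$, away from the feed inlets, $\hat h/q(h)$ is therefore close to $\sum_{\mathrm{feed}}w_iP_{\Omega'}(\cdot,\zeta_i)$. In particular
\begin{equation}\label{eq:toY}
\int_Y\partial_n\hat h\dd S\geq c\,q(h),
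\end{equation}
where $c>0$ does not depend on $\eps$.

Let $g^{\mathrm s}:=\sum_{\mathrm{side}}w_iP_{\Omega^+}(\cdot,\zeta_i)$. Comparison with the exterior of a fixed ball tangent at each side inlet shows that $g^{\mathrm s}$ is bounded on the $O_i$, uniformly in $\eps$. Thus
\begin{equation}\label{eq:side}
\int_{O_i}g^{\mathrm s}\dd S=O(\eps).
\end{equation}
Finally, we fix $\rho$ so small that the flux of $g^{\mathrm s}$ through $M$ is less than $c/2$.

\medskip
\noindent\textbf{Step 2: One round.} We construct increasing systems $(\Omega^k,g^k)$ with step functions $f^k$, starting from $\Omega^0=\Omega$. They have the structure described in (a), with a remainder $A^k$ on which $f^k=\theta$; initially $A^0=A$.

Choose a compact set $A'\subset A^k$ that carries at least half of the flux of $A^k$. Let $R\geq1$ satisfy $\Omega^+\subset B(\zeta,R)$. For small $\delta$ let $\{y_j\}$ be a maximal $4R\delta$-separated subset of $A'$. Behind each $y_j$ place a copy of $\Omega^+$ scaled by $\delta$, which we call a \emph{cell}. Its vertical direction is $n(y_j)$ and its top point is $y_j-\delta n(y_j)$. Join this point to $y_j$ by a straight tube of radius $\rho\delta$. This gives $\Omega^{k+1}$.

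Let $q_j$ be the functional $q$ of the $j$-th cell. Computations in a cell are made after rescaling it to the size of $\Omega^+$.

Let $h^0$ be the function on $\Omega^{k+1}$ generated by the sources of $\Omega^k$. Let $h^l$ be the function generated by the side inlets of the $l$-th cell, with weights $w_i$. We want to choose $t_j$ so that
\begin{equation}\label{eq:t}
g^{k+1}:=h^0+\sum_lt_lh^l\qquad\text{satisfies}\qquad q_j(g^{k+1})=t_j\quad\text{for all }j .
\end{equation}

The function $h^l$ is the sum of $g^{\mathrm s}$, extended by zero outside the $l$-th cell, and the Green potential of the flux of $g^{\mathrm s}$ through the mouth of that cell. The potential has total flux less than $c/2$, and in each cell it equals $\widehat{h^l}$. By \eqref{eq:toY}, $\sum_jq_j(h^l)\leq\frac12$ for every $l$. So the linear system \eqref{eq:t} is solved by a Neumann series, and
\[
t_j\geq q_j(h^0),\qquad\sum_jt_j\leq2\sum_jq_j(h^0).
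\]

We have $h^0\geq g^k$ on $\Omega^k$, and $g^k(y_j+\delta n(y_j))\sim\delta\,\partial_ng^k(y_j)$. Harnack's inequality along the tube gives $q_j(h^0)\geq c'\delta^{d-1}\partial_ng^k(y_j)$, where $c'$ depends only on $\Omega^+$ and $\rho$. Summing over the net, we get for small $\delta$
\begin{equation}\label{eq:kappa}
\sum_jt_j\geq\kappa\,\omega_{\Omega^k}(A^k),
\end{equation}
where $\kappa>0$ depends only on $\Omega^+$ and $\rho$, and not on $k$.

Next, $\Omega^{k+1}$ is contained in the smooth set $\Omega^k_\delta$ obtained from $\Omega^k$ by pushing the boundary outward by $O(\delta)$ near $A'$. Comparison with $\Omega^k_\delta$ shows that $h^0=O(\delta)$ on the cells, so $\sum t_j$ stays bounded as $\delta\to0$. It also shows that $h^0\to g^k$, and that the Green potentials of bounded mass on the mouths tend to zero in $\Omega^k$. By boundary regularity, as $\delta\to0$,
\begin{equation}\label{eq:old}
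g^{k+1}-g^k\to0\quad\text{in $C^2$ on compact subsets of }\overline{\Omega^k}\setminus A^k .
\end{equation}

In the $j$-th cell, $g^{k+1}=t_jg^{\mathrm s}+\widehat{g^{k+1}}$. By \eqref{eq:prop}, \eqref{eq:side} and \eqref{eq:t}, its integral over each feed opening $O_i$ is $(1+O(\eps))t_jw_i$. Hence, uniformly over all cells and rounds, as $\eps\to0$,
\begin{equation}\label{eq:new}
g^{k+1}/t_j-g'\to0\quad\text{in $C^2$ on compact subsets of }\overline{\Omega'}\setminus W .
\end{equation}

We define $f^{k+1}$ as in (a). The new remainder $A^{k+1}$ consists of what is left of $A^k$ and of the copies of $W$, together with the walls of the new balls and tubes.

\medskip
\noindent\textbf{Step 3: The harmonic function.} Let $v$ equal $u^k$ on $\Omega^k$, $u'$ on the new copies of $\Omega'$, and $\theta$ elsewhere. It is continuous in $\Omega^{k+1}$ and has the boundary values $f^{k+1}$. Its Laplacian is carried by the openings. With $G$ the Green function of $\Omega^{k+1}$,
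\[
u^{k+1}(x)-v(x)=\int_{\partial\Omega^k\cap\Omega^{k+1}}G(x,\cdot)\,\partial_nu^k\dd S+\sum_j\sum_i\int_{O_{i,j}}G(x,\cdot)\,\partial_nu'\dd S,
\]
where $O_{i,j}$ is the opening $O_i$ in the $j$-th cell. The derivative $\partial_nu^k$ is bounded near $A'$. So comparison with $\Omega^k_\delta$ shows that the first term tends to zero with $\delta$, uniformly in $x$.

Fix a cell and put $h:=G(x,\cdot)$. In the cell, $h=\hat h$ if $x$ lies outside it, and $h=\hat h+G_{\Omega^+}(x,\cdot)$ otherwise. The term $G_{\Omega^+}(x,\cdot)$ contributes $O(\eps)$, because the $O_i$ have diameter $O(\eps)$.

On $O_i$ we have $\partial_nu'=\partial_nu'(\zeta_i)+O(\eps)$. By \eqref{eq:prop} and the balance condition \eqref{eq:balance}, the term $\hat h$ therefore contributes only $O(\eps)q_j(h)$. By \eqref{eq:toY}, $c\,q_j(h)$ is at most the harmonic measure at $x$ of the $j$-th copy of $Y$.

Let $Y^{(k+1)}$ be the union of the new copies of $Y$, and let $\omega^x$ denote harmonic measure in $\Omega^{k+1}$. For small $\delta$ we obtain
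\begin{equation}\label{eq:temp}
|u^{k+1}(x)-v(x)|\leq2^{-k}\eps+O(\eps)\,\omega^x(Y^{(k+1)})+O(\eps)\,\mathbf 1_{\{x\text{ in a new cell}\}} .
\end{equation}
The sets $Y^{(k)}$ are disjoint and remain in the boundary in all later rounds, and their harmonic measures increase with the domain. A point lies in a new cell in at most one round. Summing \eqref{eq:temp} over the rounds thus gives (b) with error $O(\eps)$, for any number of rounds.

\medskip
\noindent\textbf{Step 4: Exhaustion.} In each round we take $\delta$ so small that the errors in \eqref{eq:old} are summable with small sum, both on $\Omega$ and, relative to their weights, on all earlier copies. With \eqref{eq:new} this gives (c) for any number of rounds. We also keep all cells within distance $\eps$ of $\Omega$.

Let $\Lambda_k$ be the sum of all weights $t_j$ in the first $k$ rounds. The following statements hold up to flux $o(1)(1+\Lambda_k)$, where $o(1)\to0$ as $\eps\to0$, uniformly in $k$. They follow from (c) and stability.

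\begin{itemize}
\item The lines through those gate points of $\Omega$ whose old lines ended outside $A$ still end in $\partial\Omega\setminus A$. They fill the part of this set outside the traps.
\item The lines through the gates of the side inlets end in the copies of $\partial\Omega'\setminus(W\cup Y)$. They fill the part of these sets outside the traps.
\end{itemize}

The only other gate points are those of $\Omega$ whose old lines ended in $A$. Since lines define a flux preserving bijection, the lines through these points fill the rest of the boundary. That rest consists of $A^k$ and the copies of $Y$. As $\omega'(Y)=\omega(A)$, we conclude that
\begin{equation}\label{eq:cons}
\omega_{\Omega^k}(A^k)+\Lambda_k\,\omega(A)=\omega(A)+o(1)(1+\Lambda_k).
\end{equation}

For small $\eps$, \eqref{eq:cons} gives $\Lambda_k\leq2$ for all $k$. Then \eqref{eq:kappa} shows that $\sum_k\omega_{\Omega^k}(A^k)<\infty$. So after finitely many rounds the flux of $A^k$ is less than $\eps$. We stop there and put $\tilde\Omega:=\Omega^k$. Now (a) holds, \eqref{eq:cons} gives $\Lambda_k=1+o(1)$, and the preceding description of the lines gives (d). \qed

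\end{document}
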